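\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}_1}
\newcommand{\Nu}{\mathcal{N}^1}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\NE}{\operatorname{NE}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Lo}{\operatorname{Locus}}

\title{Equidimensional contractions of Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a complex Fano manifold, and let $f\colon X\to Y$ be a contraction all of whose fibers have dimension $d$. We prove that the relative Picard number $\rho_X-\rho_Y$ is bounded by a constant which depends only on $d$, and not on the dimension of $X$. The case $d=1$ is Romano's theorem on Fano conic bundles. When $d=2$ and $f$ is flat, we obtain the sharp bound $\rho_X-\rho_Y\leq 16$, with equality only if $X$ splits off two del Pezzo surfaces of degree one.
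\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $X$ be a complex Fano manifold of dimension $n$, with Picard number $\rho_X$. This paper is about \emph{equidimensional contractions} $f\colon X\to Y$, namely contractions whose fibers all have the same dimension $d\geq 1$. We ask how much of the Picard number of $X$ can be lost in passing to $Y$.

For $d=1$ the map $f$ is a conic bundle \cite{ANDO}, and Romano \cite{ROM} proved that $\rho_X-\rho_Y\leq 8$ for every $n$. Casagrande \cite[Proposition 3.3]{CAS20} obtained a similar bound for special contractions of relative dimension one, and non-elementary conic bundles on Fano $4$-folds are studied further in \cite{MR}. For larger $d$, one has $\rho_X-\rho_Y\leq\rho_F$ when $f$ is quasi-elementary with general fiber $F$ \cite{CAS08}. Del Pezzo fibrations of small relative Picard number occur in the structure theorems of \cite{CAS14,CRS,CAS26}. To our knowledge, no general bound independent of $n$ was known for any $d\geq 2$.

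Our main result gives such a bound for every $d$ (Theorem \ref{precise} is a more precise version). We write $M_k$ for the largest Picard number of a Fano manifold of dimension at most $k$.

\begin{thm}\label{main}
For every $d\geq 1$ there is a constant $C(d)$ such that
\[\rho_X-\rho_Y\leq C(d)\]
for every Fano manifold $X$, of any dimension, and every equidimensional contraction $f\colon X\to Y$ of relative dimension $d$. More precisely, if $F$ is a general fiber and $\nu:=(-K_F)^d$, then
\[\rho_X-\rho_Y\leq \rho_F+d\nu\cdot\max\{2\nu,\,M_{2d}\}.\]
\end{thm}

The first assertion follows from the second, since Fano manifolds of a given dimension are bounded \cite{KMM}. We assume nothing on the singularities of $Y$ or of the fibers, and nothing on the other contractions of $X$.

The difference $\rho_X-\rho_Y$ is governed by the prime divisors $A_1,\dots,A_k\subset Y$ whose inverse image is reducible, see \eqref{formula}. Thus Theorem \ref{main} has the following geometric meaning.

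\begin{corollary}\label{cor}
Let $f\colon X\to Y$ be an equidimensional contraction of a Fano manifold, of relative dimension $d$. Then at most $C(d)$ prime divisors of $Y$ have reducible inverse image.
\end{corollary}

In the first new case we determine the optimal constant.

\begin{thm}\label{two}
Let $X$ be a Fano manifold and $f\colon X\to Y$ a flat contraction with $2$-dimensional fibers. Then $\rho_X-\rho_Y\leq 16$. Equality holds if and only if $X\cong S_1\times S_2\times T$ and $Y\cong\PP^1\times\PP^1\times T$, where $S_1,S_2$ are del Pezzo surfaces of degree one, $T$ is a Fano manifold or a point, and $f$ is induced by conic bundles $S_i\to\PP^1$.
\end{thm}

Products show that $C(d)\geq 8d$. The constant given by Theorem \ref{main} is much larger, and we do not determine the optimal one for $d\geq 3$ (see \S\ref{examples}).

\medskip

Let us explain the strategy. For conic bundles the divisors $A_i$ are pairwise disjoint. This is the basic point in \cite{ROM}, because it makes Casagrande's theorem on the Lefschetz defect \cite{CAS12} applicable. For $d\geq 2$ the $A_i$ can meet, and one has to work with subvarieties of codimension up to $d$ instead of divisors.

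After the preliminaries of Section 2, we develop in Section 3 a substitute, in any codimension, for the Minimal Model Program for divisors used in \cite{CAS12,ROM}. Starting from a subvariety $Z\subset X$ on which a space of divisors is numerically trivial, Proposition \ref{move} produces another subvariety, of at least the same dimension, along a minimal smoothable tree of rational curves. The proof combines the smoothing technique of Koll\'ar, Miyaoka and Mori \cite{KMM,KOL} with Givental's map from stable maps to quasimaps \cite{GIV} and the divisor relation of Lee and Pandharipande \cite{LP}.

Section 4 contains the proof of Theorem \ref{main}. In general Proposition \ref{move} gives no gain in dimension when the tree has anticanonical degree one. The reducible fibers of $f$ supply the missing gain: applying the proposition inside the fibers, we show that the locus of such curves can be a union of fiber components only if it lies over every $A_i$ that the curves detect (Proposition \ref{lines}). It follows that the classes of the $A_i$ span a space of bounded dimension. We then show that an extremal ray of $Y$ detecting many of the $A_i$ is of fiber type, with fibers of dimension at most $d$. This reduces the problem to Fano manifolds of dimension at most $2d$.

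In Section 5 we give examples and prove Theorem \ref{two}.

\section{Notation and Preliminaries}

\subsection{Notations and Conventions}
We work over $\mathbb{C}$. A \emph{contraction} is a surjective morphism with connected fibers onto a normal projective variety. As usual, $\N(X)$ and $\Nu(X)$ are the real vector spaces of one-cycles and of Cartier divisors modulo numerical equivalence, and $\NE(X)$ is the cone of effective curves. For a closed subset $Z\subseteq X$, we denote by $\N(Z,X)$ the subspace spanned by the curves in $Z$.

Let $V$ be a vector space of divisors or of divisor classes. We say that $V$ is \emph{trivial} on a class $\beta$, and write $V\cdot\beta=0$, if $L\cdot\beta=0$ for all $L\in V$. It is trivial on $Z$ if it is trivial on all the curves in $Z$.

From now on $X$ is a Fano manifold of dimension $n$, and $\deg\beta:=-K_X\cdot\beta$. The \emph{Lefschetz defect} $\delta_X$ is the maximum of $\codim\N(D,X)$ over all prime divisors $D\subset X$.

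\subsection{Preliminaries on equidimensional contractions}
We fix an equidimensional contraction $f\colon X\to Y$ of relative dimension $d\geq1$. We may assume $\dim Y\geq 1$, since otherwise our theorems are clear. We write $X_y$ for the fiber over $y$, and $F$ for a very general fiber. A curve or a class is \emph{vertical} if it is contracted by $f$. Set $\nu:=(-K_F)^d$ and $\rho_0:=\dim\N(F,X)\leq\rho_F$.

Since $Y$ is normal, $f$ is universally open \cite[14.4.4]{EGA}. In particular $X\times_YX$ is irreducible, and $f^{-1}(W)$ has pure dimension $\dim W+d$ for every irreducible closed $W\subseteq Y$. The variety $Y$ is $\mathbb{Q}$-factorial \cite[Lemma 2.7]{CAS20}. The cone $\NE(Y)$ is polyhedral, and each of its extremal rays can be contracted and is the image of an extremal ray of $\NE(X)$ \cite[\S2.5, Lemma 2.6]{CAS08}.

Let $A_i$, $i\in I$, be the finitely many prime divisors of $Y$ with reducible inverse image. Let $V_i$ be the real vector space of divisors spanned by the components of $f^{-1}(A_i)$. For $J\subseteq I$ and $P\subseteq Y$ closed, we set
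\[
w(J):=\sum_{j\in J}(\dim V_j-1)\geq |J|,\qquad I(P):=\{i\in I\mid A_i\cap P\neq\emptyset\},
\]
and $\lambda:=\max_{y\in Y}w(I(y))$. By \cite[Corollary 2.16]{CAS20} we have
\begin{equation}\label{formula}
\rho_X-\rho_Y=\rho_0+w(I).
\end{equation}

\begin{lemma}\label{local}
\begin{enumerate}[(1)]
\item Let $P\subseteq Y$ be closed and non-empty. The vertical curves in $f^{-1}(P)$ span a space of dimension at least $\rho_0+w(I(P))$. Moreover $V_i$ is not trivial on $X_y$ for any $y\in A_i$.
\item We have $\lambda\leq\nu-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y_i\in A_i$ be very general. By specialization of curves, $\N(X_y,X)$ contains $\N(F,X)$ for every $y$, and contains $\N(X_{y_i},X)$ for every $y\in A_i$. The space $V_i$ is trivial on $F$ and on $X_{y_j}$ for $j\neq i$. By Zariski's lemma, the only elements of $V_i$ which are trivial on $X_{y_i}$ are the multiples of $f^*A_i$. This gives (1). It also shows that a sum $\sum_{i\in I(y)}D_i$, with $D_i\in V_i$, is trivial on $X_y$ only if each $D_i$ is a multiple of $f^*A_i$.

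For (2), take a germ of smooth curve $(\Gamma,0)\to(Y,y)$ whose other points lie outside $\bigcup A_i$ and have smooth fibers. The fiber product $X\times_Y\Gamma$ is irreducible; let $X'$ be its normalization. The central fiber $X'_0$ maps onto $X_y$. It has degree $\nu$ with respect to $-K_X$, hence at most $\nu$ components. Pull-back gives a linear map from $\bigoplus_{i\in I(y)}V_i/\R f^*A_i$ to the space of divisors supported on $X'_0$, modulo $\R X'_0$. By the previous paragraph this map is injective, so $w(I(y))\leq\nu-1$.
\end{proof}

\subsection{Preliminaries on rational curves}\label{curves}
The class $\beta$ of a rational curve in $X$ is \emph{unsplit} if it is not the sum of the classes of two non-zero effective cycles with rational components. This is the case if $\deg\beta=1$, or if the curve has minimal degree among the rational curves in an extremal ray. We then denote by $U_\beta$ the space of rational curves of class $\beta$ with one marked point. It is proper, and all its components have dimension at least $n+\deg\beta-2\geq n-1$. The following consequence of bend-and-break is standard, see \cite[IV.2.6, IV.3.13.3]{KOL} and \cite[\S5]{ACO}.

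\begin{lemma}\label{unsplit}
Let $\beta$ be unsplit and $Z\subset X$ closed, with $\beta\notin\N(Z,X)$. Let $M\subseteq U_\beta$ be an irreducible closed set of curves with marked point in $Z$, and let $\Lo(M)$ be their union. Then $\dim\Lo(M)=\dim M+1$ and $\N(\Lo(M),X)\subseteq\N(Z,X)+\R\beta$.
\end{lemma}

For a projective variety $Q\subseteq\PP^N$, let $\Mb_{0,k}(Q,\beta)$ be the projective space of $k$-pointed stable maps of genus zero and numerical class $\beta$. In a stable map with three marked points, exactly one component is identified with $\PP^1$ by sending the three points to $0,1,\infty$. The associated \emph{quasimap} is the $(N+1)$-tuple of binary forms, up to a scalar, described as follows. It defines the map on that component. At each point where a branch of the curve is attached, it has a base point whose order is the degree of the branch. This construction is a morphism from $\Mb_{0,3}(Q,\beta)$ to a projective space \cite{GIV}.

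We denote a member of $\Mb_{0,2}(Q,\beta)$ by $(C,p,q)$. The evaluation maps are $\ev_p$ and $\ev_q$, and $\psi$ is the class of the cotangent line at $q$. If a node separates $p$ from $q$, the side containing $p$, marked at $p$ and at the node, is called an \emph{initial part} of $C$. By stability, both sides have non-zero class. If we add a third marked point on the component containing $q$, and send $p$ to $0$ and $q$ to $\infty$, we get a quasimap. It is well defined up to rescaling the coordinate of $\PP^1$, and we call it the \emph{top} of $(C,p,q)$.

\begin{lemma}\label{rigid}
Let $M\subseteq\Mb_{0,2}(Q,\beta)$ be closed. Let $L\in\Nu(Q)$ have degree zero on all initial parts of all members of $M$.
\begin{enumerate}[(1)]
\item On $M$ we have $\ev_q^*L\equiv\ev_p^*L-(L\cdot\beta)\psi$.
\item Suppose that $L\cdot\beta\neq0$, and that $\ev_p^*L$ is trivial on the fibers of $\ev_q\colon M\to Q$. Then only finitely many tops, up to rescaling, occur in each fiber of $\ev_q$.
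\end{enumerate}
\end{lemma}

\begin{proof}
Embed $Q$ in a product of projective spaces so that $L$ extends. On the space of stable maps to this product one has \cite{LP}
\[\ev_q^*L\equiv\ev_p^*L-(L\cdot\beta)\psi+\sum_{\beta'}(L\cdot\beta')D_{\beta'},\]
where $D_{\beta'}$ is the divisor of maps with an initial part of class $\beta'$. The divisors with non-zero coefficient are disjoint from $M$, and (1) follows.

Under the assumptions of (2), $\psi$ is numerically trivial on the fiber $M_x$ over a point $x$. Write the top as $a_0+a_1u+\dots+a_eu^e$, where $u$ is a coordinate vanishing at $q$ with pole at $p$, and $a_0\in\mathbb{C}^{N+1}$ is a fixed vector representing $x$. Then $a_j$ is an $(N+1)$-tuple of sections of the $j$-th power of the cotangent line. By stability $a_1,\dots,a_e$ never vanish simultaneously. So they define a morphism from $M_x$ to a weighted projective space, under which $\OO(1)$ pulls back to $\psi$. Its image is therefore finite.
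\end{proof}

\section{Smoothable trees of rational curves}

\noindent In this section $Z\subseteq X$ is a non-empty closed subset of pure dimension. Let $\mathcal{L}_Z(\alpha)\subseteq\Mb_{0,1}(X,\alpha)$ be the closure of the set of maps with irreducible domain and marked point in $Z$.

\begin{definition}
A stable map $(C,p,q)$ of class $\beta\neq0$ is \emph{$Z$-admissible} if, by gluing at $q$ a suitable non-constant stable map $R$ of genus zero, we obtain a member $(C\cup R,p)$ of some $\mathcal{L}_Z(\alpha)$. We then say that $\beta$ is a $Z$-admissible class.
\end{definition}

For a fixed class of $R$ this is a closed condition. Hence the $Z$-admissible maps form a countable union of closed sets. Every initial part of a $Z$-admissible map is $Z$-admissible.

We first show that admissibility is local along $C$, and that $R$ can be chosen free.

\begin{lemma}\label{replace}
Let $S$ be a smooth surface, fibered over a smooth curve with general fiber $\PP^1$. Let $S_0=C\cup R$ be a reduced nodal fiber, where $R\cong\PP^1$ meets $C$ at a single point $q$. Let $P$ be a local section meeting $C$ at a point $p$. Let $g$ be a holomorphic map to $X$, defined near $C$, which is non-constant on $C$ and sends $P$ into $Z$.

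Then there is a non-constant free map $h\colon R\to X$, with $h(q)=g(q)$, such that the stabilization of $(g_{|C}\cup h,\,p)$ belongs to some $\mathcal{L}_Z(\alpha)$.
\end{lemma}

\begin{proof}
The intersection form is negative definite on $C$. So there is an effective divisor $B$, supported on $C$, such that $-B$ has arbitrarily large degree on every component of $C$. We choose it so that $H^1(C,g^*T_X(-B-P-q))=0$, and set $m:=B\cdot R$.

Since $X$ is rationally connected, there is a map $h\colon R\to X$ which agrees with $g$ on the subscheme $(m+1)q$ and passes through a very general point of $X$ \cite{HT}. By the latter condition $h^*T_X(-(m+1)q)$ is globally generated \cite[II.3.10--11]{KOL}. The divisors $B+P+C$ and $R$ meet in $(m+1)q$, so $g$ and $h$ glue to a morphism $g_1\colon B+P+S_0\to X$.

For $j\geq1$, the ideal of $B+P+jS_0$ in $B+P+(j+1)S_0$ has square zero and is isomorphic to $\OO_{S_0}(-B-P)$. So the obstructions to extending $g_1$ step by step lie in $H^1(S_0,g_1^*T_X(-B-P))$. This group vanishes, because of the exact sequence
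\[0\to g^*T_X(-B-P)_{|C}(-q)\to g_1^*T_X(-B-P)_{|S_0}\to h^*T_X(-mq)\to0.\]
Therefore $g_{|C}\cup h$ extends to the formal completion of $S$ along $S_0$, and the extension agrees with $g$ on $P$. By Grothendieck's existence theorem we get a family of maps over $\mathbb{C}[[s]]$. Its generic member has domain $\PP^1$ and marked point in $Z$.
\end{proof}

\begin{remark}\label{free}
Every $Z$-admissible map is the stabilization of some $(C,p,q)$ as in Lemma \ref{replace}. Indeed, take a one-parameter smoothing as in the definition and resolve the singularities of its total space. Then contract all the components lying beyond $q$, except the one through $q$. Hence in the definition we may take $R$ irreducible and free.
\end{remark}

In the rest of the section, $\varphi$ denotes either $f$ or the constant map from $X$ to a point.

\begin{lemma}\label{join}
Let $z\neq x$ be points in the same fiber of $\varphi$. Then there is a $\{z\}$-admissible map $(C,p,q)$, contracted by $\varphi$, which sends $q$ to $x$.
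\end{lemma}

\begin{proof}
The fiber product of $\varphi$ with itself is irreducible, and the general fiber of $\varphi$ is rationally connected. So we can find a smooth surface $\Sigma$ over a disc, with general fiber $\PP^1$, and a map $\Sigma\to X$ sending fibers into fibers of $\varphi$, with two disjoint sections whose central points map to $z$ and $x$. Identify $\Sigma$ bimeromorphically with the product of the disc and $\PP^1$, with coordinates $(\tau,v)$, so that the two sections are $v=0$ and $v=1$.

For $N\gg0$ consider the meromorphic germ from $(\mathbb{C}^2,0)$ to $\Sigma$ given by
\[(s,t)\longmapsto(\tau,v)=\Bigl(t,\ \frac{t^N}{s+t^N}\Bigr).\]
For fixed $s\neq0$ this is an arc with contact of order $N$ with the first section, so it passes through the central point of that section. Thus the induced map $g$ to $X$ contracts the axis $t=0$ to $z$. The axis $s=0$ is mapped to the second section.

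View $(s,t)$ as coordinates on $\mathbb{A}^1\times\PP^1$. Blow up the origin, resolve the germ by further blow-ups over the origin, and perform semistable reduction over $s=0$. Let $C$ be the inverse image of the origin, and let $R$ and $P$ be the transforms of $s=0$ and $t=0$. Then $g(P)=z$ and $g(q)=x$. Moreover $C$ is mapped into $\tau=0$, so $g(C)$ lies in a fiber of $\varphi$. We conclude by Lemma \ref{replace}.
\end{proof}

We can now prove the main result of this section.

\begin{proposition}\label{move}
Let $V\subseteq\Nu(X)$ be a subspace which is trivial on the curves in $Z$ contracted by $\varphi$.
\begin{enumerate}[(1)]
\item If $V$ is not trivial on some fiber of $\varphi$ meeting $Z$, there is a $Z$-admissible class $\beta$ with $\varphi_*\beta=0$ and $V\cdot\beta\neq0$.
\item Let $\beta$ be such a class. Suppose that it is \emph{minimal}: $V\cdot\beta'=0$ for every $Z$-admissible class $\beta'$ such that $\beta-\beta'$ is the class of a non-zero effective cycle. Then there is an irreducible closed $Z_1\subseteq X$ with
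\[\dim Z_1\geq\dim Z+\deg\beta-1,\]
such that $V\cap\beta^\perp$ is trivial on the curves in $Z_1$ contracted by $\varphi$. Every point of $Z_1$ is joined to $Z$ by a connected curve of class $\beta$.
\end{enumerate}
\end{proposition}

A class of smallest degree as in (1) is minimal. Notice also that an admissible class of degree one is the class of a rational curve meeting $Z$.

\begin{proof}
Suppose that (1) fails. Let $z\in Z$, and let $\Gamma$ be an irreducible curve in the fiber of $\varphi$ through $z$. By Lemma \ref{join} and countability, there is a complete curve of $\{z\}$-admissible maps, contracted by $\varphi$, on which $\ev_q$ has image $\Gamma$. The space $V$ is trivial on these maps and on their initial parts. Lemma \ref{rigid}(1) gives $V\cdot\Gamma=0$, a contradiction.

Let us prove (2). By Remark \ref{free} there are a map $(C,p,q)$ of class $\beta$ and a free curve $R$, of class $\gamma$, such that $(C\cup R,p)\in\mathcal{L}_Z(\beta+\gamma)$. Let $M\subseteq\Mb_{0,2}(X,\beta)$ be the closed set of maps which become members of $\mathcal{L}_Z(\beta+\gamma)$ after gluing at $q$ some stable map of class $\gamma$.

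By minimality, $V$ is trivial on all initial parts of members of $M$. Moreover $\varphi\circ\ev_p=\varphi\circ\ev_q$ on $M$. By Lemma \ref{rigid}(1), $V\cap\beta^\perp$ is trivial on the curves in $\ev_q(M)$ contracted by $\varphi$. By Lemma \ref{rigid}(2), each fiber of $\ev_q$ contains finitely many tops up to rescaling. It remains to show that
\begin{equation}\label{goal}
\dim\ev_q(M)\geq\dim Z+\deg\beta-1.
\end{equation}

\smallskip
\noindent\textit{\textbf{Step 1}}: We construct a large family of pairs of quasimaps.

Fix an embedding of $X$, with hyperplane class $H$. Let $G$ be the inverse image of $\mathcal{L}_Z(\beta+\gamma)$ in $\Mb_{0,4}(X,\beta+\gamma)$, with marked points $p,c,a,b$. The maps with irreducible domain are dense in $G$. By the usual deformation estimate, every component of $G$ has dimension at least $\dim Z+\deg\beta+\deg\gamma+1$. Consider the morphism
\[\Phi=(\sigma,\sigma',\mu)\]
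on $G$. Here $\sigma$ and $\sigma'$ are the quasimaps associated with the triples $(p,c,a)$ and $(p,b,a)$, and $\mu\colon G\to\Mb_{0,4}\cong\PP^1$ is the cross-ratio. The morphism $\Phi$ is injective on the maps with irreducible domain. So the same lower bound holds for the components of $\Phi(G)$.

Let $\xi\in G$ be obtained from $C\cup R$ by inserting at $q$ a contracted component carrying $c$, and by placing $a$ and $b$ on $R$. Then $\mu(\xi)$ is the boundary point $\mu_0=(pc\,|\,ab)$. By Krull's theorem, the set $\Lambda:=\Phi(G)\cap\{\mu=\mu_0\}$ satisfies
\begin{equation}\label{lower}
\dim_{\Phi(\xi)}\Lambda\geq\dim Z+\deg\beta+\deg\gamma.
\end{equation}

\smallskip
\noindent\textit{\textbf{Step 2}}: We have $\dim_{\Phi(\xi)}\Lambda\leq\dim\ev_q(M)+1+\deg\gamma$.

Consider a stable map in the fiber $\Phi^{-1}(\Phi(\xi))$. The value of $\sigma'$ shows that the component selected by $(p,b,a)$ is $R$, and that all the remaining degree is attached to it at $0$. The value of $\sigma$ shows that the component selected by $(p,c,a)$ is contracted, with degree $H\cdot\beta$ attached at $0$ and degree $H\cdot\gamma$ attached at $\infty$. By stability the two components are adjacent, the first carries $a$ and $b$, and the second carries $c$. The node between them is the only one separating $\{p,c\}$ from $\{a,b\}$.

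So every member of $G$ close to this fiber and with $\mu=\mu_0$ has the form $C'\cup R'$. Here $R'$ is a small deformation of $R$, the curve $C'$ has class $\beta$, and $c$ lies on the component of $C'$ containing the node $q'$. After forgetting $c$, the map $(C',p,q')$ belongs to $M$. Since $\Phi$ is proper, the images of these members cover a neighborhood of $\Phi(\xi)$ in $\Lambda$.

Fix the image $x\in\ev_q(M)$ of $q'$. The quasimap $\sigma'$ is determined by a map $\PP^1\to X$ which is close to $R$ and sends $0$ to $x$. As $R$ is free, these maps depend on $\deg\gamma$ parameters. Apart from its base point at $\infty$, the quasimap $\sigma$ is the top of $(C',p,q')$, unless the component carrying $c$ becomes unstable. In that case $\sigma$ is determined by $x$. Hence $\sigma$ depends on at most one parameter, and Step 2 follows.

Together with \eqref{lower}, this proves \eqref{goal}.
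\end{proof}

\begin{remark}
Starting from a point and iterating Proposition \ref{move}, one recovers the generalized Mukai inequality $\rho_X(\iota_X-1)\leq n$, where $\iota_X$ is the pseudo-index. That inequality was proved in \cite{OAI} by means of quantum cohomology. It gives no information when $X$ contains curves of degree one, and these are the main difficulty in what follows.
\end{remark}

\section{Main Theorem on equidimensional contractions}

\noindent We begin by applying Proposition \ref{move} inside the fibers of $f$.

\begin{proposition}\label{descent}
Let $Z\subseteq X$ be irreducible and closed, and let $J\subseteq I$. Assume that $V_j$ is trivial on the vertical curves in $Z$ for every $j\in J$. Then there is an irreducible closed $W\subseteq f(Z)$, with $\dim W\geq\dim Z-d$, which is contained in every $A_j$, $j\in J$, that it meets.
\end{proposition}

\begin{proof}
We use induction on $|J|$. If $f(Z)$ meets no $A_j$ with $j\in J$, take $W=f(Z)$. Otherwise $V:=\sum_{j\in J}V_j$ is not trivial on some fiber meeting $Z$, by Lemma \ref{local}(1). Proposition \ref{move}, with $\varphi=f$, gives a vertical class $\beta$ with $V\cdot\beta\neq0$, and a subvariety $Z_1$ with $\dim Z_1\geq\dim Z$ and $f(Z_1)\subseteq f(Z)$.

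Set $J_1:=\{j\in J\mid V_j\cdot\beta=0\}\subsetneq J$. If $j\in J_1$, then $V_j$ is trivial on the vertical curves in $Z_1$. If $j\in J\setminus J_1$, every connected curve of class $\beta$ lies over a point of $A_j$, so $f(Z_1)\subseteq A_j$. The induction hypothesis for $Z_1$ and $J_1$ gives $W$.
\end{proof}

The next statement replaces the disjointness of the $A_i$ for conic bundles.

\begin{corollary}\label{start}
Every irreducible closed $P\subseteq Y$ contains an irreducible closed $W$, with $\dim W\geq\dim P-d$, which is contained in every $A_i$ that it meets.
\end{corollary}

\begin{proof}
Cutting $f^{-1}(P)$ with $d$ general hypersurfaces of large degree, we find an irreducible $Z$ which is finite and surjective over $P$. It contains no vertical curves, so Proposition \ref{descent} applies with $J=I$.
\end{proof}

We now draw two consequences for unsplit classes. Both use the following observation. Let $\beta$ be unsplit and not vertical, let $y\in Y$, and let $M_y\subseteq U_\beta$ be an irreducible closed set of dimension at least $d$, with marked points in $X_y$. By Lemma \ref{unsplit}, $\Lo(M_y)$ has dimension at least $d+1$, and its curves have class in $\N(X_y,X)+\R\beta$. In particular its vertical curves have class in $\N(X_y,X)$, so $V_j$ is trivial on them for all $j\notin I(y)$. Hence Proposition \ref{descent} gives:

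\begin{enumerate}[$(*)$]
\item All curves in $P_y:=f(\Lo(M_y))$ have class proportional to $f_*\beta$. Moreover $P_y$ contains a curve which lies in every $A_j$ such that $y\notin A_j$ and $A_j\cdot f_*\beta\neq0$.
\end{enumerate}

\begin{proposition}\label{lines}
Let $W\subset Y$ be irreducible and closed. Let $\beta$ be an unsplit class with $f_*\beta\notin\N(W,Y)$, and assume that a rational curve of class $\beta$ meets $f^{-1}(W)$. Then there is an irreducible closed $W_1\subseteq Y$, which is a union of images of such curves, with
\[\dim W_1\geq\dim W,\qquad\N(W_1,Y)\subseteq\N(W,Y)+\R f_*\beta.\]
If $\dim W_1=\dim W$, then every $A_i$ with $A_i\cdot f_*\beta\neq0$ contains $W_1$.
\end{proposition}

\begin{proof}
Let $M$ be a component of the set of members of $U_\beta$ with marked point in $f^{-1}(W)$. Then $\dim M\geq\dim W+d-1$. By Lemma \ref{unsplit}, the set $W_1:=f(\Lo(M))$ has the first two properties.

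Suppose that $\dim W_1=\dim W$, and take a general point $y\in W_1$. Since $W_1\neq W$, we have $y\notin W$. The curves of $M$ meeting $X_y$ depend on at least $d$ parameters, so they give a set $M_y$ as above. As $f_*\beta\notin\N(W,Y)$, the set $P_y\cap W$ is finite. Hence the images of the curves of $M_y$ all pass through $y$ and through a fixed point of $W$.

It follows that $P_y$ is an irreducible curve. Otherwise a complete one-dimensional subfamily would give a $\PP^1$-bundle over a curve, mapping onto a surface in $Y$ and contracting two disjoint curves, which is impossible. By $(*)$, an $A_i$ with $y\notin A_i$ and $A_i\cdot f_*\beta\neq0$ would contain $P_y$, and hence $y$. So every $A_i$ with $A_i\cdot f_*\beta\neq0$ contains the general point $y$ of $W_1$.
\end{proof}

\begin{proposition}\label{cover}
Let $\beta$ be unsplit and not vertical. Let $\ell\in U_\beta$ have its marked point over $y\in Y$, and set $J:=\{j\notin I(y)\mid A_j\cdot f_*\beta\neq0\}$. If $J\neq\emptyset$ and $\bigcap_{j\in J}A_j=\emptyset$, then every component of $U_\beta$ containing $\ell$ maps onto $Y$.
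\end{proposition}

\begin{proof}
Such a component has dimension at least $n-1$. If it does not map onto $Y$, its fiber over $y$ has dimension at least $d$. Then $(*)$ gives a curve in $\bigcap_{j\in J}A_j$.
\end{proof}

\begin{thm}\label{precise}
Let $f\colon X\to Y$ be an equidimensional contraction of a Fano manifold, of relative dimension $d$.
\begin{enumerate}[(1)]
\item The classes of the divisors $A_i$ span a subspace of $\Nu(Y)$ of dimension at most $d(\lambda+1)\leq d\nu$.
\item Let $R$ be an extremal ray of $\NE(Y)$, and set $I_R:=\{i\in I\mid A_i\cdot R\neq0\}$. If $w(I_R)>2\lambda$, then the contraction of $R$ is of fiber type, and its fibers have dimension at most $d$. In this case, for a general fiber $P$, the inverse image $X_P:=f^{-1}(P)$ is a Fano manifold of dimension at most $2d$, and $\rho_0+w(I_R)<\rho_{X_P}$.
\end{enumerate}
\end{thm}

\begin{proof}[\textbf{Proof of (1)}]
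We consider pairs $(W,J)$, where $W\subseteq Y$ is irreducible and closed and $J\subseteq I$. Let $V(W,J)\subseteq\Nu(Y)$ be the space of linear combinations of the $A_j$, $j\in J$, which are trivial on $W$. Set
\[\kappa(W,J):=\dim V(W,J),\qquad e(W,J):=\max_{y\in W}|J\cap I(y)|.\]
We always have $0\leq e(W,J)\leq\lambda$.

\smallskip
\noindent\textit{\textbf{Step 1}}: If $\kappa(W,J)>0$, there is a pair $(W_1,J_1)$ of one of the following types.
\begin{enumerate}[(a)]
\item $\dim W_1>\dim W$, $J_1=J$, and $\kappa(W_1,J_1)\geq\kappa(W,J)-1$.
\item $\dim W_1=\dim W$, and for some $r\geq1$ we have $\kappa(W_1,J_1)\geq\kappa(W,J)-r$ and $e(W_1,J_1)\leq e(W,J)-r$.
\end{enumerate}

Apply Proposition \ref{move} to the constant map, with $Z=f^{-1}(W)$ and $V=f^*V(W,J)$, and let $\beta$ be a minimal class. If $\deg\beta\geq2$, then $\dim Z_1>\dim W+d$, and $W_1:=f(Z_1)$ gives (a).

If $\deg\beta=1$, Proposition \ref{lines} applies and gives $W_1$. If $\dim W_1>\dim W$, we have (a) again. Otherwise set $J_1:=\{j\in J\mid W_1\not\subseteq A_j\}$ and $r:=|J\setminus J_1|$. We have $A_j\cdot f_*\beta=0$ for all $j\in J_1$, and in particular $r\geq1$. The combinations of the $A_j$, $j\in J_1$, which are trivial on $W$ are then trivial on $W_1$. This gives the inequality for $\kappa$.

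Now let $y\in W_1$. It lies on a curve $\Gamma\subseteq W_1$ which meets $W$ and is the image of a curve of class $\beta$. Every $A_j$ with $j\in J_1\cap I(y)$ contains $\Gamma$, because $A_j\cdot\Gamma=0$. The same holds for the $r$ divisors indexed by $J\setminus J_1$. Looking at a point of $\Gamma\cap W$, we get $|J_1\cap I(y)|+r\leq e(W,J)$. So we have (b).

\smallskip
\noindent\textit{\textbf{Step 2}}: Conclusion.

By Corollary \ref{start} there is $W_0\subseteq Y$, of codimension at most $d$, contained in every $A_i$ that it meets. Set $J_0:=I\setminus I(W_0)$. Then $|I(W_0)|\leq\lambda$ and $e(W_0,J_0)=0$. Moreover $V(W_0,J_0)$ is the whole span of the $A_j$, $j\in J_0$.

Starting from $(W_0,J_0)$, we apply Step 1 as long as $\kappa>0$. There are at most $d$ moves of type (a). In a run of consecutive moves of type (b), the sum of the numbers $r$ is at most $\lambda$. No move of type (b) occurs before the first move of type (a), because there $e=0$. No move occurs after the $d$-th move of type (a), because then $W=Y$ and $\kappa=0$. So the process ends with $\kappa=0$, and $\kappa(W_0,J_0)\leq d+(d-1)\lambda$. Adding $|I(W_0)|\leq\lambda$, we obtain (1).

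\medskip
\noindent\textbf{\textit{Proof of (2)}}.
Choose an extremal ray of $\NE(X)$ mapping onto $R$, and in it a rational curve $\ell$ of minimal degree. Its class $\beta$ is unsplit. Take $y\in f(\ell)$ and set $J:=I_R\setminus I(y)$. Then $w(J)>\lambda$, so $J\neq\emptyset$ and $\bigcap_{j\in J}A_j=\emptyset$. By Proposition \ref{cover}, curves with class in $R$ cover $Y$. Thus the contraction of $R$ is of fiber type.

Suppose that one of its fibers has a component of dimension greater than $d$. By Corollary \ref{start}, that component contains a positive-dimensional $W$ which lies in every $A_i$ that it meets. But $W$ meets $A_j$ for all $j\in J$, since its curves have class in $R$. This contradicts $\bigcap_{j\in J}A_j=\emptyset$.

Finally, $X_P$ is a general fiber of a contraction of $X$, so it is a Fano manifold, and its dimension is at most $2d$. We have $I_R\subseteq I(P)$, and $X_P$ contains non-vertical curves. So Lemma \ref{local}(1) gives $\rho_{X_P}\geq\dim\N(X_P,X)>\rho_0+w(I_R)$.
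\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
The extremal rays of $\NE(Y)$ span $\N(Y)$, and no $A_i$ is numerically trivial. So, by Theorem \ref{precise}(1), there are at most $d\nu$ extremal rays $R$ such that the sets $I_R$ cover $I$. For each of them, Theorem \ref{precise}(2) and Lemma \ref{local}(2) give $w(I_R)\leq\max\{2\nu,M_{2d}\}$. Hence
\[|I|\leq w(I)\leq d\nu\cdot\max\{2\nu,M_{2d}\},\]
and we conclude by \eqref{formula}.
\end{proof}

\section{Related results and Examples}

\subsection{Examples with $\rho_X-\rho_Y=8d$}\label{examples}
Let $S_1,\dots,S_d$ be del Pezzo surfaces of degree one, each with a conic bundle $S_i\to\PP^1$, and let $T$ be a Fano manifold or a point. The induced map
\[S_1\times\dots\times S_d\times T\longrightarrow(\PP^1)^d\times T\]
is flat of relative dimension $d$, and its relative Picard number is $8d$. There are $7d$ divisors $A_i$, and up to $d$ of them pass through one point. It is natural to ask whether $8d$ is the optimal value of $C(d)$. When $Y$ is a point, this amounts to a linear bound for the Picard number of Fano manifolds, which our results do not provide.

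It is essential in Theorem \ref{main} that $-K_X$ is ample, and not just $f$-ample. Indeed a smooth conic bundle surface can have any number of singular fibers.

\subsection{Complements on case $d=2$}
We now prove Theorem \ref{two}. Here $d=2$ and $f$ is flat, so that $Y$ is smooth. We use three known results.
\begin{enumerate}[(i)]
\item If $\delta_X\geq4$, then $X$ is the product of a del Pezzo surface and a Fano manifold \cite[Theorem 1.1]{CAS12}.
\item A Fano $3$-fold has Picard number at most $10$ \cite{MM}.
\item A Fano $4$-fold with Picard number greater than $12$ is a product of surfaces \cite{CAS24}.
\end{enumerate}
We also use that a contraction of a product of Fano manifolds is a product of contractions \cite[Lemma 2.10]{ROM}. First we improve Lemma \ref{local}(2).

\begin{lemma}\label{five}
If $y\in A_i$ for some $i$, then $\dim\N(X_y,X)\leq5$. Hence, if $I\neq\emptyset$, we have $\rho_0+\lambda\leq5$ and $\lambda\leq4$.
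\end{lemma}

\begin{proof}
The fiber $X_y$ is a local complete intersection surface, with dualizing sheaf $\OO_{X_y}(K_X)$. It is not integral, being a flat limit of reducible fibers. Since $Rf_*\OO_X=\OO_Y$, we have $h^0(\OO_{X_y})=1$.

Let $E$ be a reduced irreducible component of $X_y$. By duality $\omega_E(-K_X)\cong\mathcal{H}om(\OO_E,\OO_{X_y})$. This is a proper ideal of $\OO_{X_y}$, so it has no non-zero sections. Let $S$ be the minimal resolution of the normalization $E'$ of $E$, and let $L$ denote the pull-back of $-K_X$. Then $L$ is nef and big on $S$, and $h^0(K_S+L)=h^0(K_{E'}+L)=0$.

By Kawamata's non-vanishing theorem for surfaces \cite[Theorem 3.1]{KAW}, $K_S+L$ is not nef. On the other hand $L$ is positive on every $(-1)$-curve of $S$. So either $S\cong\PP^2$, or $S$ is a $\PP^1$-bundle over a curve and $L$ has degree one on its fibers. In particular $\dim\N(E,X)\leq2$.

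Suppose that $E$ has multiplicity one in $X_y$ and that $L^2=1$. We claim that $S\cong\PP^2$. The map $\omega_E(-K_X)\to\OO_E$ is non-zero, so $-(K_{E'}+L)$ is linearly equivalent to an effective divisor. This divisor is non-zero, because $h^0(K_{E'}+L)=0$. Hence $(K_S+L)\cdot L<0$. If $S$ is a $\PP^1$-bundle, its base is therefore rational. Then $L^2=1$ forces $S\cong\mathbb{F}_1$, with $L$ trivial on the $(-1)$-curve, which is impossible.

Thus every component with $\dim\N(E,X)=2$ contributes at least $2$ to the degree $\nu\leq9$ of $X_y$, and there are at most four such components. Since $X_y$ is connected and Cohen--Macaulay, it is connected in codimension one \cite{HAR}. So its components can be ordered in such a way that each one after the first shares a curve with an earlier one. This gives $\dim\N(X_y,X)\leq1+4$. The last assertion follows from Lemma \ref{local}(1).
\end{proof}

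\begin{proof}[Proof of Theorem \ref{two}]
The products in the statement have $\rho_X-\rho_Y=16$. For the rest we use induction on $n$.

\smallskip
\noindent\textit{\textbf{Step 1}}: It is enough to show that $\rho_X-\rho_Y\leq15$ when $\delta_X\leq3$.

If $\delta_X\geq4$, then $X\cong S\times X'$ with $S$ a del Pezzo surface, and $f=(f_1,f_2)$ with both factors equidimensional. If $f_1$ is an isomorphism, we apply the induction hypothesis to $f_2$. If $f_1$ is constant, then $f_2$ is an isomorphism and $\rho_X-\rho_Y\leq9$. Otherwise $f_1$ and $f_2$ are conic bundles. By \cite[Theorem 1.1]{ROM}, each has relative Picard number at most $8$, with equality only if it is induced by a del Pezzo factor of degree one. This proves Step 1.

\smallskip
From now on $\delta_X\leq3$. We may assume $I\neq\emptyset$, since otherwise $\rho_X-\rho_Y=\rho_0\leq9$. For non-empty $J\subseteq I$, the space $\sum_{j\in J}V_j$ has dimension at least $w(J)+1$ in $\Nu(X)$: its restriction to vertical curves has rank $w(J)$, and it contains the classes $f^*A_j$. Therefore
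\begin{equation}\label{defect}
w(I\setminus I(D))\leq2\quad\text{for every irreducible closed $D\subseteq Y$ with $\codim D\leq1$.}
\end{equation}

Take $W\subseteq Y$ of codimension at most $2$ as in Corollary \ref{start}, and set $J:=I\setminus I(W)$. Then $w(I(W))\leq\lambda$. By \eqref{formula} and Lemma \ref{five}, it suffices to prove that
\begin{equation}\label{enough}
w(J)\leq10\qquad\text{or}\qquad\rho_0+w(J)\leq11.
\end{equation}
By \eqref{defect} we may assume that $\codim W=2$ and $J\neq\emptyset$.

Set $Z:=f^{-1}(W)$, and let $V\subseteq\Nu(X)$ be spanned by the $V_j$, $j\in J$. Fix an ample divisor $H$ on $Y$. Among the $Z$-admissible classes with $V\cdot\beta\neq0$, choose $\beta$ with $f^*H\cdot\beta$ as small as possible, and then with $\deg\beta$ as small as possible. This class is minimal. Set $J_1:=\{j\in J\mid A_j\cdot f_*\beta\neq0\}$.

\smallskip
\noindent\textit{\textbf{Step 2}}: We may assume that $\deg\beta=1$, that $w(J\setminus J_1)\leq2$, and that a component of $U_\beta$ maps onto $Y$.

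If $\deg\beta\geq2$, Proposition \ref{move} gives a subvariety of codimension at most one on which $V\cap\beta^\perp$ is trivial. Then $w(J)\leq\delta_X\leq3$, and we are done.

So $\beta$ is the class of a curve $\ell$ of degree one meeting $Z$. This curve meets $f^{-1}(A_j)$ for some $j\in J$ without lying in it, so $J_1\neq\emptyset$. Let $W_1$ be given by Proposition \ref{lines}. It is covered by curves meeting $W$. Hence it lies in no $A_j$ with $j\in J$, and it is disjoint from $A_j$ for $j\in J\setminus J_1$. So $\dim W_1>\dim W$, and \eqref{defect} gives $w(J\setminus J_1)\leq2$.

If the $A_j$ with $j\in J_1$ have a common point, then $w(J)\leq\lambda+2\leq6$. Otherwise we apply Proposition \ref{cover} at a point of $f(\ell)\cap W$.

\smallskip
\noindent\textit{\textbf{Step 3}}: Either $-K_Y\cdot f_*\beta=2$, or the $A_j$ with $j\in J$ are all numerically proportional.

Let $\mathcal{H}$ be a component of $\operatorname{Hom}(\PP^1,Y)$ containing the images of the curves in that component of $U_\beta$. Evaluation at $0$ maps $\mathcal{H}$ onto $Y$. So the general member of $\mathcal{H}$ is free, and $\dim\mathcal{H}=\dim Y+b+1$, where $b+1:=-K_Y\cdot f_*\beta\geq2$. The general member lifts to $X$ by \cite{GHS}. By specialization, every member lifts.

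Take a component of the set of members of $\mathcal{H}$ sending $0$ into $W$, and mark its curves at $p=0$ and $q=\infty$. Let $N$ be the closure of this family in $\Mb_{0,2}(Y,f_*\beta)$. Then $\dim N\geq\dim W+b$.

Let $\alpha$ be the class of an initial part of a member of $N$. Write this member as the limit of a one-parameter family in $\mathcal{H}$ with $0$ mapped into $W$, and lift the family to $X$ after a base change. The stable limit of the lifts has an initial part of some class $\beta'$ with $f_*\beta'=\alpha$. This class is $Z$-admissible, and $f^*H\cdot\beta'<f^*H\cdot\beta$. By the choice of $\beta$, we get $A_j\cdot\alpha=0$ for all $j\in J$.

So Lemma \ref{rigid} applies to $N$ with $L=A_j$, $j\in J$, and $\ev_p^*A_j\equiv0$. A map with irreducible domain is determined by its top. Hence part (2) of the lemma shows that $\ev_q\colon N\to Y$ is generically finite onto its image, and so $b\leq2$. If $b=2$, then $\ev_q$ is surjective. By part (1), the classes $\ev_q^*A_j$ are all multiples of $\psi$, so the $A_j$ are proportional.

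\smallskip
\noindent\textit{\textbf{Step 4}}: The inequality \eqref{enough} holds.

Suppose first that $b=1$, and let $c\in\mathcal{H}$ be general. Evaluation is smooth along free curves, so by generic smoothness $X_c:=X\times_Y\PP^1$ is a smooth $3$-fold. Since $-K_Y\cdot c=2$, the divisor $-K_{X_c}$ is the pull-back of $-K_X$ under a finite map. Thus $X_c$ is Fano. The curve $c$ meets $A_j$ for all $j\in J_1$. So Lemma \ref{local}(1) and (ii) give $\rho_0+w(J_1)\leq9$, and therefore $\rho_0+w(J)\leq11$.

Suppose now that the $A_j$ with $j\in J$ are proportional. Then $J\subseteq I_R$ for some extremal ray $R$ of $\NE(Y)$. By Theorem \ref{precise}(2), either $w(J)\leq2\lambda\leq8$, or $\rho_0+w(J)<\rho_{X_P}$ with $\dim X_P\leq4$. We are done unless $\rho_{X_P}>12$.

In that case $X_P\cong S_1\times S_2$ by (ii) and (iii). The contraction $X_P\to P$ is not a projection, because its fibers over the $A_j$ are not integral. So it is a product of two conic bundles, and $P\cong\PP^1\times\PP^1$. A general line in one ruling of $P$ has class in $R$, so it meets all the $A_j$ with $j\in J$. Its inverse image is isomorphic to $S_1\times\PP^1$. Lemma \ref{local}(1) now gives $\rho_0+w(J)\leq9$, which completes the proof.
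\end{proof}

\end{document}
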